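# One island in probability, two islands almost surely: universal localisation in the parabolic and Bouchaud–Anderson models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the parabolic Anderson model on $\mathbb Z^d$ with an arbitrary non-constant i.i.d. potential, subject only to a moment condition. We prove that the solution concentrates on one island with probability tending to one, and on two islands at all large times almost surely. On each island it is asymptotically proportional to a local ground state. The law may be bounded, atomic or irregular, and the same results hold for the Bouchaud–Anderson model. We deduce the conjectured criterion for complete localisation, two-cities theorems for Weibull and double-exponential potentials, and the order of the island's radius for bounded potentials of Biskup–König type.

## 1. Introduction

Let $d\ge1$, and let $\omega(x)=(\xi(x),\sigma(x))$, $x\in\mathbb Z^d$, be i.i.d. with values in $\mathbb R\times[1,\infty)$. The two components may be dependent. With $\Delta f(x)=\sum_{y\sim x}(f(y)-f(x))$, consider
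$$\partial_tu=\Delta(u/\sigma)+\xi u,\qquad u(0,\cdot)=\mathbf 1_{\{0\}},\qquad U(t)=\sum_xu(t,x).$$
We take the Feynman–Kac solution $u(t,y)=\mathbf E_0[e^{\int_0^t\xi(X_s)ds};X_t=y]$, where $X$ jumps from $x$ to each neighbour at rate $1/\sigma(x)$.

The case $\sigma\equiv1$ is the parabolic Anderson model (PAM) [9]. The general case is, up to a rescaling of time, the Bouchaud–Anderson model (BAM) of Muirhead and Pymar [15]. Our only standing assumption is:

**(A)** $\xi(0)$ is not constant, $\mathbb E\,\xi(0)_+^p<\infty$ for some $p>d$, and $\mathbb E(|\xi(0)|+\sigma(0))^{\varepsilon}<\infty$ for some $\varepsilon>0$.

The exponent $d$ cannot be lowered, since the PAM with a Pareto potential of index less than $d$ has no finite solution [9].

### Previous results

The central prediction about these models is that almost all the mass lies on a single small island. Sznitman [18], for Poissonian obstacles, and Gärtner, König and Molchanov [8], for double-exponential and somewhat heavier tails, proved concentration on $t^{o(1)}$ islands. A single island has since been obtained for particular families of laws.

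- **Pareto tails.** König, Lacoin, Mörters and Sidorova [12] proved concentration on one site in probability (*complete localisation*) and on two sites almost surely (the *two-cities theorem*).
- **Exponential, Weibull and stretched double-exponential tails.** Localisation in probability was proved in [13, 17, 7, 14].
- **Smooth double-exponential tails.** Biskup, König and dos Santos [4] obtained one bounded island in probability.
- **Hard obstacles**, $\xi\in\{0,-\infty\}$, $d\ge2$. Ding and Xu [6] obtained one island in probability; see also [5].
- **The BAM.** Complete localisation holds for Weibull potentials [15], and for double-exponential potentials with unbounded traps [16].

Three problems remained. First, concentration on one island for bounded and almost bounded potentials, two of the four universality classes of [11], is described as open in [4, §3.1] and [16, §1.1]. Second, almost sure two-cities theorems beyond the Pareto case are conjectured in [4] and [16]. Third, [15, §1.2.1] records the conjecture that, under suitable regularity, the PAM localises completely whenever $\log g(x)=o(x)$, where $g(x)=-\log\mathbb P(\xi(0)>x)$.

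### Results

Let $|x|$ be the supremum norm and $B(z,r)=\{x:|x-z|\le r\}$. Let $M_k(t,r)$ be the largest fraction of $U(t)$ carried by a union of $k$ boxes of radius $r$. For a box $B$, let $\varphi_B$ be the positive Dirichlet eigenfunction of $u\mapsto\Delta(u/\sigma)+\xi u$ in $B$, normalised to have sum one.

**Theorem 1.** *Assume (A), and put $\varepsilon_t=e^{-(\log t)^2}$.*

*(a) With probability at least $1-C\exp(-c(\log t)^{1/(4d)})$, we have $M_1(t,(\log t)^3)\ge1-\varepsilon_t$.*

*(b) Almost surely, $M_2(t,(\log t)^3)\ge1-\varepsilon_t$ for all large $t$.*

*(c) Almost surely, $M_1(t,(\log t)^3)\le\frac12$ for an unbounded set of times $t$.*

*(d) In (a), one may also require that $u(t,\cdot)/U(t)$ is within $\ell^1$-distance $\varepsilon_t$ of some $\varphi_B$. In (b), the same holds with a convex combination of two such functions. These boxes have radius at most $(\log t)^{12d}$.*

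The size of the island depends on the law. Say that the model *localises on scale* $\varrho_t$ if for every $\varepsilon>0$ there is an $A$ such that

- $\mathbb P(M_1(t,A\varrho_t)>1-\varepsilon)\to1$, and
- almost surely, $M_2(t,A\varrho_t)>1-\varepsilon$ for all large $t$.

Thus scale $0$ means complete localisation together with the two-cities theorem. Define
$$b(s)=\inf\{x:\mathbb P(\xi(0)>x)\le e^{-s}\}.$$

**Theorem 2.** *Assume (A).*

*(i) If $b(\theta s)-b(s)\to\infty$ as $s\to\infty$ for some $\theta\in(1,2)$, the model localises on scale $0$. For every $\theta>2$ there is a PAM with $b(\theta s)-b(s)\to\infty$ and $\log g(x)=o(x)$ that does not localise completely.*

*(ii) If $\liminf_{s\to\infty}(b(\theta s)-b(s))>0$ for some $\theta\in(1,2)$, the PAM localises on scale $1$.*

*(iii) Assume the Gärtner–Molchanov regularity condition [10]: for some $\rho\in[0,\infty]$, $b(\theta s)-b(s)\to\rho\log\theta$ for all $\theta>1$. Then the PAM localises completely if and only if $\rho=\infty$, that is, if and only if $\log g(x)=o(x)$.*

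*(iv) Let $\xi$ and $\sigma$ be independent. Suppose that $(b(\theta s)-b(s))/\rho(s)\to\chi(\theta)$ for all $\theta>0$, where $\rho(s)>0$ and $\chi$ is continuous and strictly increasing. If $\mathbb P(\sigma(0)>A/\rho(s))=e^{-o(s)}$ for every $A>0$, the BAM localises on scale $0$.*

*(v) Let $\sigma\equiv1$ and $\xi\le0$. Suppose that $t^{-1}\log U(t)\sim-\alpha(\log t)^{-2}$ almost surely, with $\alpha$ regularly varying of positive index. Then the PAM localises on scale $\alpha(\log t)$. This scale is optimal: almost surely, $M_1(t,0)\le C\alpha(\log t)^{-d}$ for large $t$.*

Part (i) includes Gaussian and Weibull potentials. Parts (ii) and (iv) give, under (A), the two-cities theorems conjectured in [4] and [16]. Part (iv) also applies to lighter tails, for example to $\mathbb P(\xi(0)>-x)=e^{-1/x}$, $x>0$, with Pareto traps.

Biskup and König [3, Theorem 1.5] proved the hypothesis of (v) for their class of bounded potentials. In particular it holds with $\alpha(s)=\mathrm{const}\cdot s^{1/d}$ whenever $\xi\le0$ has an atom at $0$. So for a Bernoulli potential the island has radius of order exactly $(\log t)^{1/d}$.

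We do not treat hard obstacles, or the very heavy lower tails and traps allowed in [4, 15, 16]. We also do not identify scaling limits for the position of the island.

### Method

An island at $z$ with eigenvalue $\lambda$ has logarithmic weight close to $t\lambda-\Phi_\lambda(z)$, where $\Phi_\lambda$ is a travel cost. The task is to exclude ties between these weights without knowing the law of $\lambda$.

We take from Ding and Xu [6] the use of quantiles of local eigenvalues, and the idea that random positions break ties. They implement this through rates of convergence for subadditive functionals. We show instead that the level sets of $\Phi_\lambda$ are porous, uniformly in $\lambda$, by an argument like the one for annular decay in doubling spaces [19]. Since the weights are affine in $t$, one spatial estimate then excludes triple ties at all times at once.

The decomposition of paths by their best site follows [15]. Lemma 3.3 is one step of a multiscale argument of the kind used in Anderson localisation.

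## 2. Preliminaries

Constants $c,C>0$ may change from line to line and never depend on $T$. Throughout, $T$ is a large power of $2$ and $t\in[T,2T]$. Put
$$N=\log T,\quad \delta=1/T,\quad \ell=\lceil N^{1/(4d)}\rceil,\quad L=\lceil N^{5/2}\rceil,\quad K=N^{10d},\quad L'=\lceil N^{11d}\rceil .$$
Fix $\beta\in(d/p,1)$ and an integer $q$ with $q(1-\beta)\ge2$. Put
$$R=T^q,\qquad \Lambda=B(0,R^2),\qquad m(\lambda)=\log(2+\lambda_+).$$

An event holds *w.h.p.* if its probability is at least $1-Ce^{-c\ell}$. This property survives intersections of $N^C$ events. By Borel–Cantelli, such an event holds almost surely for all large dyadic $T$.

For finite $D$, let $H_D=\sigma^{-1}\Delta+\xi$ with zero boundary condition. It is self-adjoint on $\ell^2(D,\sigma)$, with eigenvalues $\lambda_1(D)\ge\lambda_2(D)\ge\cdots$. The top eigenvalue is monotone in $D$ and $\xi$, and
$$\max_D(\xi-2d/\sigma)\le\lambda_1(D)\le\max_D\xi.$$
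A *ground state* is a non-negative eigenfunction $f$ for $\lambda_1$, extended by zero. For a box $B$, $\varphi_B$ is proportional to $\sigma f$. We write $\lambda_1(D;\zeta)$ when $\xi$ is replaced by $\zeta$, and we set
$$\lambda(x)=\lambda_1(B(x,L)).$$

Let $p^D_s=e^{sH_D}$, and let $p_s$ be the Feynman–Kac kernel on $\mathbb Z^d$. For $\lambda>\lambda_1(D)$ put
$$V=V_\lambda=\sigma(\lambda-\xi),\qquad G=G^D_\lambda=(-\Delta+V)^{-1}\ \text{ on }D.$$
Then $G(x,y)$ is the sum of $\prod_i(2d+V(x_i))^{-1}$ over paths $(x_i)$ from $x$ to $y$ in $D$. Also $\int_0^\infty e^{-\lambda s}p_s^D(x,y)\,ds=G(x,y)\sigma(y)$. Writing $\tau$ for hitting times, we have for $x,y\in D$:
$$G(x,y)\le(\lambda-\lambda_1(D))^{-1},\tag{2.1}$$
$$(2d+V(y))\,G(x,y)=\mathbf 1_{x=y}+\sum_{y'\sim y}G(x,y'),\tag{2.2}$$
$$F_\lambda(x,y):=\mathbf E_x\big[e^{\int_0^{\tau_y}(\xi(X_s)-\lambda)ds};\tau_y<\tau_{D^c}\big]=\frac{G(x,y)}{G(y,y)}\le(2d+V(y))\,G(x,y),\tag{2.3}$$
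$$e^{-\lambda s}p^D_s(x,y)\le(2d+V(y))\,G(x,y).\tag{2.4}$$
Here (2.1) holds because $\sigma\ge1$ gives $-\Delta+V\ge\lambda-\lambda_1(D)$ on $\ell^2(D)$. For (2.4), insert $p^D_{s+v}(x,y)\ge p^D_s(x,y)e^{v(\xi(y)-2d/\sigma(y))}$ into the integral formula.

**Lemma 2.1.** *Suppose that $V$ and $V'$ differ at $n$ sites of $D$, that $|V|,|V'|\le T^C$, and that $-\Delta+V\ge\delta$ and $-\Delta+V'\ge\delta$. Then the Green functions satisfy $G\le T^{C'n}G'$ entrywise.*

*Proof.* By monotonicity, we may replace $V'$ by $\max(V,V')$. We may then change one site at a time. If $V'=V+v\mathbf 1_{\{w\}}$ with $v\ge0$, the resolvent identity gives
$$G(x,y)-G'(x,y)=v\,G(w,w)F(x,w)G'(w,y).$$
The first-passage weight $F(x,w)$ does not depend on $V(w)$. So $F(x,w)G'(w,y)$ is the part of $G'(x,y)$ coming from paths through $w$. Hence $G\le(1+v/\delta)G'$. ∎

We use the van den Berg–Kesten–Reimer inequality [2, 1]. For events $E_1,E_2$ depending on finitely many independent variables, it bounds by $\mathbb P(E_1)\mathbb P(E_2)$ the probability that two disjoint sets of variables certify $E_1$ and $E_2$ respectively.

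**Lemma 2.2.** *If $B$ is a box and $\lambda_2(B)>a$, then $B$ contains disjoint sets $D_\pm$ with $\lambda_1(D_\pm)>a$. Consequently $\mathbb P(\lambda_2(B)>a)\le\mathbb P(\lambda_1(B)>a)^2$.*

*Proof.* A second eigenfunction $f$ takes both signs. On $D_\pm=\{\pm f>0\}$ we have $Hf_\pm\ge\lambda_2(B)f_\pm$. Use $f_\pm$ as test functions. Each of $D_\pm$ certifies $\lambda_1(B)>a$. ∎

## 3. Exponential decay for an arbitrary law

Let $S$ be a discrete-time simple random walk from $y$, and let $\tau$ be the first time that $|S-y|=\ell$. The mean exit time of this box is $O(\ell^2)$ from every starting point. So we can fix $\kappa=c/\ell^2$ such that $\mathbf E(1-\kappa/2d)^{-2\tau}\le4$. Define the base level
$$\lambda_*=\inf\{a:\mathbb P(\xi(0)-\kappa/\sigma(0)>a)\le e^{-\ell}\}.$$
Fix $a_*$ with $\mathbb P(\xi(0)<a_*)>0$ and $\mathbb P(\xi(0)>a_*)>0$. Then $\lambda_*\ge a_*$ for large $T$.

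**Lemma 3.1.** *There is an event "$y$ is good", determined by $\omega$ on $B(y,\ell)$ and holding w.h.p., on which the following is true. If $\lambda\ge\lambda_*$, $h\ge0$ and $(-\Delta+V_\lambda)h\le0$ on $B(y,\ell-1)$, then*
$$h(y)\le e^{-cm(\lambda)\ell}\max_{B(y,\ell)}h.$$

*Proof.* Let $w_\lambda=(1+(\lambda-\xi)_+/2d)^{-1}$. For $\lambda\ge a_*$ we have $\mathbb Ew_\lambda(0)\le\mathbb Ew_{a_*}(0)<1$. For large $\lambda$ we have $\mathbb Ew_\lambda(0)\le4d/\lambda+\mathbb P(\xi(0)>\lambda/2)\le C/\lambda$. So there is $c_0>0$ with $\mathbb Ew_\lambda(0)\le e^{-c_0m(\lambda)}$ for all $\lambda\ge a_*$.

Put $Y_\lambda=\mathbf E\prod_{i<\tau}w_\lambda(S_i)$. The walk visits at least $\ell$ distinct sites before time $\tau$, so $\mathbb EY_\lambda\le e^{-c_0m(\lambda)\ell}$. Call $y$ *good* if

- $V_{\lambda_*}\ge-\kappa$ on $B(y,\ell)$, and
- $Y_\lambda\le e^{-c_0m(\lambda)\ell/2}$ for all $\lambda\in\lambda_*+\{0,1,2,\dots\}$.

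This holds w.h.p., by the definition of $\lambda_*$ and Markov's inequality. Since $Y_\lambda$ decreases in $\lambda$ and $m(\lambda+1)\le2m(\lambda)$, a good site has $Y_\lambda\le e^{-c_0m(\lambda)\ell/4}$ for all $\lambda\ge\lambda_*$.

On $B(y,\ell)$ we have $(1+V_\lambda/2d)^{-1}\le(1-\kappa/2d)^{-1}w_\lambda$. Optional stopping, Cauchy–Schwarz and $w_\lambda\le1$ now give
$$h(y)\le\mathbf E\Big[h(S_\tau)\prod_{i<\tau}(1+V_\lambda(S_i)/2d)^{-1}\Big]\le2Y_\lambda^{1/2}\max_{B(y,\ell)}h.\qquad∎$$

Other sites are called *bad*. Let $r_0$ be the least power of $2$ above $e^{c_1\ell}$, where $c_1>0$ is so small that w.h.p. $B(0,2r_0)$ contains no bad site. Note that $r_0$ exceeds every fixed power of $N$.

A *scale* is a power of $2$ in $(r_0,R]$. There are at most $CN$ scales. For $r_0<|z|\le R$, let $r(z)$ be the scale $r$ with $r/2<|z|\le r$. For each scale put
$$a_r=\inf\{a\ge\lambda_*:\mathbb P(\lambda(0)>a)\le(N^5/r)^d\},\qquad\Lambda_r=B(0,rN^2).$$
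The level $a_r$ is non-decreasing in $r$. Whether or not there are atoms,
$$\mathbb P(\lambda(0)>a_r)\le(N^5/r)^d,\qquad\text{and}\qquad \mathbb P(\lambda(0)\ge a_r)\ge(N^5/r)^d\ \text{ if }a_r>\lambda_*.\tag{3.1}$$

Call $\omega$ *regular* if the following hold, with suitable constants $C$.

- **(R1)** $B(0,2r_0)$ has no bad site. For each $x\in\Lambda$, the bad sites of $B(x,L)$ can be covered by at most $N$ boxes of radius $2\ell$.
- **(R2)** For $k\ge r_0$, $|\xi|+\sigma\le k^C$ on $B(0,k)$. For $k\ge R$, $\xi\le k^\beta$ on $B(0,k)$.
- **(R3)** For $x,y\in\Lambda$, the sum of $\log(\sigma(1+|\xi|))$ along the path from $x$ to $y$ that adjusts the coordinates in order is at most $C(|x-y|+N)$.
- **(R4)** Some $z\in B(0,T^{1/4})$ has $\lambda(z)\ge\lambda_*+T^{-1/4}$.
- **(R5)** For each scale $r$, at most $N^{8d}$ sites $x\in\Lambda_r$ have $\lambda(x)>a_r$. If $a_r>\lambda_*$, some $z\in B(0,r/N^2)$ has $\lambda(z)\ge a_r$.
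- **(R6)** For each scale $r$ and $|z|\le r$, the box $B(z,4L')$ does not contain two disjoint sets that each lie in a box of radius $L$ and each have $\lambda_1>a_r$.

**Lemma 3.2.** *The environment is regular w.h.p.*

*Proof.* (R1): If the covering fails, there are more than $N$ bad sites in $B(x,L)$ at mutual distances greater than $2\ell$. The total probability of this is at most $|\Lambda|(CL^de^{-c\ell})^N$.

(R2): Use (A), Markov's inequality and a union bound.

(R3): The summands are i.i.d. with an exponential moment. Use Chernoff's bound and a union bound over the $T^C$ pairs.

(R4): Choose $k\le C\ell$ so that the lowest Dirichlet eigenvalue of $-\Delta$ in $B(0,k)$ is at most $\kappa/2$. The inequality $\sigma(\xi-\lambda_*)\ge\kappa$ holds throughout a given box of radius $k$ with probability at least $e^{-\ell(2k+1)^d}\ge e^{-C\sqrt N}$. So w.h.p. it holds on some $B(z,k)\subset B(0,e^{N^{2/3}})$. By (R2), $\sigma\le e^{CN^{2/3}}$ on this box. The variational principle gives $\lambda(z)\ge\lambda_*+\frac\kappa2e^{-CN^{2/3}}$.

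(R5): The variables $\lambda(x)$ are independent within each residue class modulo $2L+1$. By (3.1), each class has a binomial number of exceedances in $\Lambda_r$, with mean at most $CN^{7d}/L^d$. Chernoff's bound gives the first claim. If $a_r>\lambda_*$, the number of sites of one class in $B(0,r/N^2)$ with $\lambda(z)\ge a_r$ is binomial with mean at least $c(N^3/L)^d\ge c\sqrt N$. This gives the second.

(R6): Such a pair of sets certifies $\lambda(x)>a_r$ and $\lambda(y)>a_r$ disjointly, for some $x,y\in B(z,5L')$. The total probability at scale $r$ is at most $r^dN^C(N^5/r)^{2d}\le N^{C'}r_0^{-d}$. ∎

From now on $\omega$ is regular unless stated otherwise. By (R2), (R4) and (R5), the values of $\xi$, $\sigma$ and $\lambda(\cdot)$ on $\Lambda$, and the levels $\lambda_*$ and $a_r$, are at most $T^C$ in absolute value.

The point of the next lemma is that the decay rate does not depend on the tiny spectral gap $\delta$.

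**Lemma 3.3.** *Let $x\in D\subset\Lambda$, $\zeta\le\xi$ and $\lambda\ge\lambda_*$. Suppose $\lambda_1(D\cap B(x,L);\zeta)\le\lambda-\delta$. If $h\ge0$ vanishes off $D$ and $(-\Delta+\sigma(\lambda-\zeta))h=0$ on $D\cap B(x,L)$, then*
$$h(x)\le e^{-cm(\lambda)L}\max_{B(x,L)}h.$$

*Proof.* We have $(-\Delta+V_\lambda)h\le0$ on all of $B(x,L)$. Put $W=\ell\lceil N\rceil$ and $h_j=\max_{B(x,2jW)}h$. Consider the layers
$$\{y:2jW\le|y-x|\le2(j+1)W\},\qquad0\le j<\lfloor L/2W\rfloor.$$
There are at least $cN^{5/4}$ of them. By (R1), at most $2N$ contain a bad site.

Suppose layer $j$ has no bad site. Applying Lemma 3.1 successively $\lceil N\rceil$ times gives $h\le e^{-cm(\lambda)W}h_{j+1}$ on the sphere $|y-x|=(2j+1)W$. Let $Q$ be the part of $D$ strictly inside this sphere. Representing $h$ on $Q$ by its boundary values and using (2.1), we get
$$h_j\le2d|Q|\,\delta^{-1}e^{-cm(\lambda)W}h_{j+1}\le e^{-cm(\lambda)W/2}h_{j+1},$$
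because $W/N\to\infty$. For the other layers use $h_j\le h_{j+1}$. Multiplying these bounds proves the lemma. ∎

**Lemma 3.4.** *Let $D\subset\Lambda$, $\zeta\le\xi$ and $a\ge\lambda_*$. Suppose that every $x\in D$ satisfies $\zeta(x)\le a$ or $\lambda_1(D\cap B(x,L);\zeta)\le a$. Then $\lambda_1(D;\zeta)\le a+\delta$. For $\lambda\ge a+2\delta$, the Green function with potential $\zeta$ satisfies*
$$G^D_\lambda(x,y)\le e^{CL-c|x-y|}.$$

*Proof.* Suppose $\lambda_1(D;\zeta)>a+\delta$, and let $x$ maximise a ground state $h$. Since $\Delta h(x)\le0$, we have $\zeta(x)\ge\lambda_1(D;\zeta)>a$. So Lemma 3.3 applies at $x$ and gives $h(x)<h(x)$, a contradiction.

For the second claim, apply Lemma 3.3 to $G(\cdot,y)$ repeatedly until the current site is within distance $L$ of $y$. Then use (2.1). ∎

Similarly, applying Lemma 3.1 at the maximum of the ground state of $B(z,L)$ shows, by (R1), that
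$$\lambda(z)<\lambda_*\qquad\text{for }|z|\le r_0.\tag{3.2}$$

## 4. The weight of an island

**Lemma 4.1.** *Let $B=B(z,k)\subset\Lambda$ with $k\ge1$. Then*
$$p_s(z,z)\ge e^{s\lambda_1(B)-CNk}\quad(s\ge0),\qquad\log U(s)\ge s\lambda_1(B)-CN(|z|+k)\quad(s\ge1).$$

*Proof.* Let $f$ be the ground state of $B$, normalised in $\ell^2(\sigma)$. Then $\max f\ge T^{-C}$. By the eigenvalue equation, values of $f$ at neighbouring sites of $B$ differ by a factor at most $T^C$. So $f(z)\ge e^{-CNk}$, and the first bound follows from $p_s(z,z)\ge e^{s\lambda_1(B)}\sigma(z)f(z)^2$.

For the second, make the walk follow a fixed shortest path to $z$ with all holding times less than $T^{-C'}$. This has probability at least $e^{-CN|z|}$. For large $C'$, the journey takes time less than $1$ and changes the exponent by $O(1)$. Then apply the first bound. ∎

With (R4) and (R5), this gives, for all $t\in[T,2T]$ and all scales $r$,
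$$\log U(t)\ge t\lambda_*+T^{1/2},\qquad\log U(t)\ge ta_r-Cr/N.\tag{4.1}$$

Let $\bar u(s,y)=p_s^{B(0,R)}(0,y)$. The number of jumps of $X$ up to time $t$ is dominated by a Poisson variable of mean $4dT$. Decomposing according to $k=\max_{s\le t}|X_s|$ and using (R2) and (4.1), we obtain
$$\|u(t,\cdot)-\bar u(t,\cdot)\|_1\le\sum_{k>R}e^{2Tk^\beta-k}\le e^{-K}U(t).\tag{4.2}$$
The same tail estimate shows that $t\mapsto u(t,\cdot)$ is continuous in $\ell^1$.

For $z\in B(0,R)$ define
$$\mu(z)=\max(\lambda(z),\lambda_*)+2\delta,\qquad D_z=\{x\in B(0,R):\lambda(x)\le\lambda(z)\},$$
$$\Psi_s(z)=s\mu(z)+\log G^{D_z}_{\mu(z)}(0,z)\in[-\infty,\infty).$$
Lemma 3.4 gives $\lambda_1(D_z)\le\mu(z)-\delta$, so the Green function exists. We take it to be zero if $0\notin D_z$.

**Lemma 4.2.** *For all $s\ge0$,*
$$\Psi_s(z)\le s\mu(z)-c|z|+CL,\qquad\bar u(s,y)\le e^{CL}\sum_{z\in B(0,R)}e^{\Psi_s(z)-c|z-y|}.$$

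*Proof.* The first bound is Lemma 3.4. For the second, let $z$ maximise $\lambda(\cdot)$ on the range of a path. The path then stays in $D_z$ and visits $z$. Apply the strong Markov property at $\tau_z$, followed by (2.3) and (2.4). Such paths contribute at most
$$T^Ce^{s\mu(z)}\,G^{D_z}_{\mu(z)}(0,z)\,G^{D_z}_{\mu(z)}(z,y).$$
Bound the last factor by Lemma 3.4. ∎

Call $z$ a *leader at time $t$* if $\Psi_t(z)\ge\log U(t)-K$. By (4.2) and Lemma 4.2, there is a leader at every $t\in[T,2T]$.

We now replace $\Psi$ by a weight whose travel cost no longer depends on $z$ through the domain. For a scale $r$, flatten the high islands by setting
$$\xi_r(x)=\begin{cases}\min(\xi(x),\lambda_*)&\text{if }\lambda(x)>a_r,\\ \xi(x)&\text{otherwise.}\end{cases}$$
Lemma 3.4 applies with $D=\Lambda_r$, $\zeta=\xi_r$ and $a=a_r$. For $\lambda\ge a_r+2\delta$, let $G^r_\lambda$ and $F^r_\lambda$ be the Green function and first-passage weight for $(\Lambda_r,\xi_r)$. Define the *travel cost*
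$$\Phi_{r,\lambda}(x)=-\log G^r_\lambda(0,x).$$

**Lemma 4.3.** *Let $z$ be a leader at time $t$. Then $r_0<|z|\le R/2$. With $r=r(z)$,*
$$\lambda(z)\ge a_r+\delta,\qquad|z|\le CT(1+\lambda(z)_+),\qquad t\lambda(z)\ge\log U(t)-2K,\tag{4.3}$$
$$\big|t\mu(z)-\Phi_{r,\mu(z)}(z)-\log U(t)\big|\le2K,\qquad\Psi_t(z)\le\log U(t)+2K.\tag{4.4}$$

*Proof.* Write $\mu=\mu(z)$. Lemma 4.2 gives
$$t\mu\ge\log U(t)+c|z|-K-CL.$$
The first bound in (4.1) now forces $\lambda(z)>\lambda_*$, so $|z|>r_0$ by (3.2). The second bound in (4.1) gives $t(\mu-a_r)\ge cr$, and hence $\lambda(z)\ge a_r+\delta$. The other two claims in (4.3) follow from the display and $\log U(t)\ge-CT$. Since $\lambda(z)\le(2R)^\beta$, we also get $|z|\le R/2$.

Write $\Phi=\Phi_{r,\mu}(z)$. For (4.4) it suffices to prove
$$\Psi_t(z)-K\le t\mu-\Phi\le\log U(t)+K.$$

*Left inequality.* Iterating (2.2) gives $\Phi\le CNr$. By (2.3) and Lemma 3.4, paths leaving $\Lambda_r$ contribute at most $e^{CL-crN^2}\le e^{-\Phi}$ to $G^{D_z}_\mu(0,z)$. The other paths contribute $G^{D_z\cap\Lambda_r}_\mu(0,z)$. By (R5) and Lemma 2.1, replacing $\xi$ by $\xi_r$ changes this by a factor at most $\exp(CN^{8d+1})$. Enlarging the domain to $\Lambda_r$ then gives $G^{D_z}_\mu(0,z)\le e^{K-\Phi}$.

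*Right inequality.* Split the expectation defining $F^r_\mu(0,z)$ according to whether $\tau_z\le t$. On $\{\tau_z\le t\}$, use $\xi_r\le\xi$ and the bound $e^{(t-\tau_z)\mu}\le e^{CNL}p_{t-\tau_z}(z,z)$ from Lemma 4.1. On $\{\tau_z>t\}$, use $e^{-\mu(\tau_z-t)}\le e^{-a(\tau_z-t)}$, where $a=a_r+2\delta\le\mu$. This yields
$$e^{t\mu}F^r_\mu(0,z)\le e^{CNL}U(t)+e^{ta}F^r_a(0,z).$$
By Lemma 3.4 and (4.1), the last term is at most $e^{ta_r-cr}\le U(t)$. Finally, $e^{-\Phi}\le TF^r_\mu(0,z)$ by (2.1) and (2.3). ∎

## 5. Excluding ties

**Lemma 5.1 (thin level sets).** *There is $\eta>0$ such that, for every regular $\omega$, every scale $r$, every $\lambda\ge a_r+2\delta$ and every $v\in\mathbb R$, the set*
$$A=\{z:r/2<|z|\le r,\ |\Phi_{r,\lambda}(z)-v|\le r^{1/2}\}$$
*has at most $Cr^{d-\eta}$ elements.*

*Proof.* Let $\psi=\Phi_{r,\lambda}/m(\lambda)$. We have
$$2d+\sigma(\lambda-\xi_r)\le Ce^{m(\lambda)}\sigma(1+|\xi|).$$
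So (2.2) and (R3) give
$$|\psi(x)-\psi(y)|\le C_2(|x-y|+N),\qquad x,y\in\Lambda_r.\tag{5.1}$$

Let $x\in A$ and $r^{3/4}\le s\le r/8$. Apply Lemma 3.3 to $G^r_\lambda(0,\cdot)$ successively $\lfloor s/4L\rfloor$ times, starting at $x$. The boxes used do not contain the origin. We obtain a site $x'$ with
$$|x'-x|\le s/4,\qquad\psi(x')\le\psi(x)-c_2s.\tag{5.2}$$
The constants $c_2$ and $C_2$ do not depend on $\lambda$. Fix an odd integer $n\ge\max(3,3C_2/c_2)$.

Let $Q$ be a lattice cube whose side $s\in[r^{3/4},r/8]$ is a power of $n$. Divide it into $n^d$ equal subcubes. We claim that one of them misses $A$.

If the central subcube misses $A$, we are done. Otherwise take $x\in A$ in it. The site $x'$ of (5.2) lies in $Q$. By (5.1), on the subcube containing $x'$ we have
$$\psi\le\psi(x)-c_2s+C_2(s/n+N)\le\psi(x)-c_2s/2.$$
The oscillation of $\psi$ on $A$ is at most $3r^{1/2}$, so this subcube misses $A$. This proves the claim.

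Cover $B(0,r)$ by boundedly many cubes whose side is the largest power of $n$ below $r/8$. The claim can be iterated through $\frac14\log_nr-C$ generations. Each generation removes at least a fraction $n^{-d}$ of the remaining volume. ∎

Call a family of sites *separated* if their mutual distances exceed $2L$.

**Proposition 5.2.** *W.h.p., there is no $t\in[T,2T]$ with three separated leaders. For each fixed $t\in[T,2T]$, w.h.p. there are no two separated leaders at time $t$, with constants independent of $t$.*

*Proof.* Fix scales $r_1,r_2,r_3$ and separated sites $z_i$ with $r(z_i)=r_i$. Put $l_i=\lambda(z_i)$, computed in $\omega$. Let $\omega'$ be obtained by resampling $\omega$ independently on $\bigcup_iB(z_i,L)$. Then $l_1,l_2,l_3,\omega'$ are independent, and their joint law does not depend on the sites $z_i$.

Suppose that $\omega$ and $\omega'$ are regular, that the $z_i$ are leaders for $\omega$ at a common time, and that $l_1\le l_2\le l_3$. By Lemma 4.3, $l_i>a_{r_i}$ and $\mu(z_i)=l_i+2\delta$. Write
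$$l_2=wl_1+(1-w)l_3,$$
where $w\in[0,1]$ is a function of $(l_1,l_2,l_3)$. Let $\Phi_i$ and $\Phi_i'$ denote $\Phi_{r_i,l_i+2\delta}$ computed in $\omega$ and $\omega'$. Combining the three instances of (4.4) eliminates both $t$ and $U(t)$:
$$|\Phi_2(z_2)-w\Phi_1(z_1)-(1-w)\Phi_3(z_3)|\le4K.$$

The flattened environments $(\xi_r,\sigma)$ built from $\omega$ and $\omega'$ agree outside $\bigcup_iB(z_i,2L)$. By Lemmas 3.4 and 2.1, $|\Phi_i-\Phi'_i|\le CNL^d\le K$. Therefore
$$|\Phi'_2(z_2)-w\Phi'_1(z_1)-(1-w)\Phi'_3(z_3)|\le6K\le r_2^{1/2}.\tag{5.3}$$

Now take a union bound over $(z_1,z_2,z_3)$. Since the law of $(l_1,l_2,l_3,\omega')$ is the same for all separated triples, we may use a single copy of these variables and count the triples inside the expectation.

If $\omega'$ is regular, Lemma 5.1 shows that for each $(z_1,z_3)$ at most $Cr_2^{d-\eta}$ sites $z_2$ satisfy (5.3). If $\omega'$ is not regular, we count all triples. So the probability that $\omega$ is regular and such a triple of leaders exists is at most
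$$\prod_{i=1}^3\Big[(3r_i)^d\,\mathbb P(\lambda(0)>a_{r_i})\Big]\cdot\Big(Cr_2^{-\eta}+\mathbb P(\omega'\text{ is not regular})\Big)\le N^Ce^{-c\ell},$$
by (3.1) and Lemma 3.2. Summing over the scales proves the first statement.

For two leaders at a fixed time $t$, the same argument applies with (5.3) replaced by
$$|\Phi_2'(z_2)-\Phi_1'(z_1)-t(l_2-l_1)|\le6K.\qquad∎$$

## 6. Proof of Theorem 1

Call $z$ a *candidate* if $r_0<|z|\le R$ and $\lambda(z)>a_{r(z)}$. Every leader is a candidate. By (R6) and the monotonicity of $a_r$,
$$\text{two candidates are at distance at most }2L\text{ or more than }3L'.\tag{6.1}$$
An *island* is a box $B(Z,L')$ centred at a leader $Z$.

**Proposition 6.1.** *Let $\omega$ be regular and $t\in[T,2T]$. Let $(Z_i)$ be a maximal separated family of leaders at time $t$, and put $B_i=B(Z_i,L')$. Then there are weights $w_i\ge0$ with sum one such that*
$$\Big\|\frac{u(t,\cdot)}{U(t)}-\sum_iw_i\varphi_{B_i}\Big\|_1\le e^{-K/3}.$$
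*Moreover, $\varphi_{B_i}$ has mass at most $e^{-cL}$ outside $B(Z_i,2L)$.*

*Proof.* By (6.1), the $B_i$ are disjoint and their outer boundaries lie outside $\bigcup_iB_i$. Every leader is within $2L$ of some $Z_i$. Hence, for all $z\in B(0,R)$ and $y\notin\bigcup_iB_i$,
$$\Psi_t(z)-c|z-y|\le\log U(t)-K.\tag{6.2}$$
For a non-leader this holds by definition. For a leader it follows from (4.4), because $|z-y|\ge L'/2$ and $L'/K\to\infty$. By Lemma 4.2, the mass of $\bar u(t,\cdot)$ outside $\bigcup_iB_i$ is at most $e^{-K/2}U(t)$.

Fix one of the islands $B=B(Z,L')$, and let $r=r(Z)$. We claim that
$$\lambda_2(B)\le a_r+\delta.$$
Otherwise Lemma 2.2 gives disjoint sets $D_\pm\subset B$ with $\lambda_1(D_\pm)>a_r+\delta$. Lemma 3.4 then gives sites $x_\pm$ with $\lambda_1(D_\pm\cap B(x_\pm,L))>a_r$, contradicting (R6).

We have $0\notin B$ and $B\subset B(0,R)$. On $B$, the function $v=\bar u/\sigma$ therefore solves
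$$\partial_sv=H_Bv+J,\qquad v(0,\cdot)=0,\qquad J(s,x)=\sigma(x)^{-1}\sum_{y\sim x,\ y\notin B}v(s,y).$$
Let $P$ be the projection in $\ell^2(B,\sigma)$ onto the orthogonal complement of the ground state. Duhamel's formula and Lemma 4.2 give
$$\|Pv(t)\|\le\int_0^te^{(t-s)\lambda_2(B)}\|J(s)\|\,ds\le e^{CL}\max_{s,z,y}\exp\big((t-s)a_r+\Psi_s(z)-c|z-y|\big).$$
The maximum is over $s\in[0,t]$, $z\in B(0,R)$, and $y$ in the outer boundary of $B$.

The exponent is affine in $s$, so it suffices to bound it at the endpoints. At $s=t$ it is at most $\log U(t)-K$, by (6.2). At $s=0$ it is at most $ta_r-c|y|+CL$, by Lemma 4.2. Since $|y|\ge r/3$, this is again at most $\log U(t)-K$, by (4.1).

Passing from $v$ in $\ell^2(\sigma)$ to $\bar u$ in $\ell^1$ costs a factor $T^C$. So on $B$, $\bar u(t,\cdot)$ is within $\ell^1$-distance $e^{-K/2}U(t)$ of a non-negative multiple of $\varphi_B$. Summing over the islands, using (4.2) and normalising the weights proves the first claim.

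Finally, let $f$ be the ground state of $B$, and let $x\in B$ satisfy $|x-Z|>2L$. By (R6) and (4.3),
$$\lambda_1(B\cap B(x,L))\le a_r\le\lambda_1(B)-\delta.$$
Lemma 3.3 gives $f(x)\le e^{-cL}\max f$. Since $1\le\sigma\le T^C$, the second claim follows. ∎

Parts (a), (b) and (d) of Theorem 1 follow from Lemma 3.2, Propositions 5.2 and 6.1, and Borel–Cantelli.

For (c), suppose that for every large $t$ some box $B(Y_t,(\log t)^3)$ carries more than half of the mass. By Proposition 6.1, for $t\in[T,2T]$ the site $Y_t$ is within $3N^3$ of a candidate. By (6.1), being within distance $2L$ is an equivalence relation on candidates, and distinct classes are more than $3L'$ apart.

By continuity, the boxes at times $t$ and $t'$ intersect when $t'$ is close enough to $t$. So the class next to $Y_t$ is locally constant, and hence constant on $[T,2T]$. Thus $|Y_{2T}-Y_T|\le7N^3$. Summing over dyadic times gives $|Y_T|=O(N^4)$. This contradicts $|Y_T|\ge r_0-3N^3$. ∎

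## 7. Proof of Theorem 2

By Propositions 5.2 and 6.1, it remains to study $\varphi_B$, uniformly over the islands $B=B(Z,L')$.

For a scale $r$, put $s=s_r=d\log(r/N^5)$. Then $\mathbb P(\lambda(0)>a_r)\le e^{-s}$. Uniformly in $r$, we have $s\ge c\ell$ and $r^dN^C=e^{s+o(s)}$. A union bound gives the following principle.

$(*)$ Fix $\eta>0$. If events $E_{r,z}$ have probability at most $N^Ce^{-(1+\eta)s_r}$, then w.h.p. none of them occurs for any scale $r$ and any $|z|\le r$.

Write $\lambda=\lambda_1(B)$ and $\varphi=\varphi_B$, and recall that $\lambda>a_r$ for $r=r(Z)$. The equation $(\lambda-\xi)\varphi=\Delta(\varphi/\sigma)$ on $B$ implies
$$\sum_B(\lambda-\xi)_+\,\varphi\le2d,\qquad\sum_B(\lambda-\xi)\,\varphi\le0.\tag{7.1}$$

### Complete localisation: the first claim of (i), and (iv)

For $\theta\in(1,2)$, the probability that $B(z,L')$ contains two sites with $\xi>b(s/\theta)$ is at most $N^Ce^{-2s/\theta}$. By $(*)$, w.h.p. every island contains a site $x_*$ such that
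$$\xi\le b(s/\theta)\quad\text{on }B\setminus\{x_*\}.\tag{7.2}$$

Since $\lambda(0)\ge\xi(0)-2d$, we have $a_r\ge b(s)-2d$. Under the hypothesis of (i), $\lambda-\xi$ therefore tends to infinity uniformly on $B\setminus\{x_*\}$. The first bound in (7.1) gives $\varphi(x_*)\to1$.

For (iv), fix a small $\eta>0$. By independence and $\lambda(0)\ge\xi(0)-2d/\sigma(0)$,
$$e^{-s}\ge\mathbb P\big(\xi(0)>a_r+\eta\rho(s)\big)\;\mathbb P\Big(\sigma(0)>\frac{2d}{\eta\rho(s)}\Big).$$
Hence $\lambda>a_r\ge b((1-\eta)s)-\eta\rho(s)$ for large $T$. By $(*)$, w.h.p. $\xi(x_*)\le b((1+\eta)s)$ in every island. Use (7.2) with $\theta=3/2$ and the second bound in (7.1). This gives
$$1-\varphi(x_*)\le\frac{\chi(1+\eta)-\chi(1-\eta)+2\eta}{\chi(1-\eta)-\chi(2/3)-2\eta}.$$
The right side tends to $0$ with $\eta$. ∎

**In the rest of the paper, $\sigma\equiv1$.**

### Failure of complete localisation: (iii), and the second claim of (i)

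Suppose that $\xi(0)_+$ has all moments. Then $\max_{B(0,2R)}\xi\le T^{o(1)}$ almost surely. By (4.3), all islands lie in $B(0,t^{1+o(1)})$.

Suppose also that for some $\eta,\gamma>0$, along a sequence of times, the following event has probability tending to one: some pair $e$ of neighbouring sites in $B(0,t^{1-\eta})$ satisfies
$$\lambda_1(e)\ge\max_{B(0,t^{1+\eta})}\xi-2d+2\gamma.\tag{7.3}$$
By Lemma 4.1 and (4.3), every island at time $t$ then has $\lambda\ge\lambda_1(e)-o(1)\ge\max_B\xi-2d+\gamma$. The eigenvalue equation gives
$$\gamma\varphi(x)\le\sum_{y\sim x}\varphi(y)\le1-\varphi(x).$$
So $\varphi\le1/(1+\gamma)$ everywhere, and complete localisation fails.

To verify (7.3), we use that a pair with potential values $x\ge y$ has $\lambda_1\ge x-2d+1/(1+x-y)$.

In (iii), the case $\rho=\infty$ is covered by (i). Let $\rho<\infty$. Then $b(s)=O(\log s)$, so $\xi(0)_+$ has all moments. Put $s=d\log t$. With probability tending to one:

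- the maximum in (7.3) is at most $b((1+2\eta)s)$, and
- some neighbouring pair in $B(0,t^{1-\eta})$ has values at least $b((1-3\eta)s)$ and $b(\eta s)$.

Hence (7.3) holds whenever
$$2\gamma<\frac1{1+\rho\log(1/\eta)}-\rho\log\frac{1+2\eta}{1-3\eta}.$$
The right side is positive for small $\eta$. The regularity condition also gives $b(s)/\log s\to\rho$, so $\rho=\infty$ is equivalent to $\log g(x)=o(x)$. This proves (iii).

For the counterexample in (i), fix $\theta>2$. Let $\xi(0)$ take values in $\{n^2:n\ge0\}$, with $\mathbb P(\xi(0)\ge n^2)=\exp(-\theta^n)$ for $n\ge1$. Then $b(\theta s)-b(s)\to\infty$ and $\log g(x)=O(\sqrt x)$.

Choose $\theta'$ and $\eta>0$ with $2<(1-\eta)\theta'<(1+\eta)\theta'<\theta$, and take times with $d\log t=\theta'\theta^n$. With probability tending to one, the maximum in (7.3) is $n^2$, and some neighbouring pair in $B(0,t^{1-\eta})$ has both values equal to $n^2$. So (7.3) holds with $\gamma=1/2$. ∎

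### The radius of the island: (ii) and (v)

The next lemma is the standard passage from a Poincaré inequality to exponential concentration.

**Lemma 7.1.** *Suppose $\lambda_1(B)-\lambda_2(B)\ge\gamma>0$. Let $f$ be the ground state with $\|f\|_2=1$, and put $k=\lceil2/\sqrt\gamma\,\rceil$. Then there is a site $x_0$ such that*
$$\sum_{|x-x_0|\ge jk}f(x)\le Ck^{d/2}\,2^{-j/4}\qquad\text{for all }j\ge1.$$

*Proof.* Let $\nu=f^2$. Applying the spectral gap to $f\psi$ gives
$$\gamma\operatorname{Var}_\nu(\psi)\le\sum_{\{x,y\}:\,x\sim y}f(x)f(y)(\psi(x)-\psi(y))^2.$$
Let $h$ be a coordinate function minus an integer median of that coordinate under $\nu$. Take $\psi=\min(1,(h-jk)_+/k)$ with $j\ge0$. Its support has $\nu$-measure at most $\frac12$, so $\operatorname{Var}_\nu\psi\ge\frac12\nu(\psi^2)$. Therefore
$$\nu(h\ge(j+1)k)\le\frac2{\gamma k^2}\,\nu(h\ge jk)\le\tfrac12\,\nu(h\ge jk).$$
The same holds for $-h$. If $x_0$ is the vector of medians, then $\nu(|x-x_0|\ge jk)\le2d\,2^{-j}$. Apply Cauchy–Schwarz on each shell $ik\le|x-x_0|<(i+1)k$ and sum over $i\ge j$. ∎

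**Proof of (ii).** Choose $\gamma,s_0>0$ such that $b(\theta v)\ge b(v)+2\gamma$ for $v\ge s_0$. Fix $\theta<\theta_1<\theta_2<2$ and an integer $n\ge d/\gamma$. We claim that, for large $T$ and all scales $r$,
$$\mathbb P\big(\lambda_1(B(0,n))>a_r-2\gamma\big)\le e^{-s/\theta_2},\qquad s=s_r.\tag{7.4}$$

Write $\xi(x)=b(\Gamma_x)$ with i.i.d. standard exponential variables $\Gamma_x$. The probability that $\sum_{B(0,n)}\Gamma_x>s/\theta_1$ is $o(e^{-s/\theta_2})$. So if (7.4) fails, there are values $(v_x)$ with $\sum v_x\le s/\theta_1$ for which the potential $b(v_x)$ gives $\lambda_1(B(0,n))>a_r-2\gamma$.

If $\Gamma_x\ge\theta(v_x+s_0)$ throughout $B(0,n)$, then $\xi(x)\ge b(v_x)+2\gamma$ there, and so $\lambda(0)>a_r$. This event has probability at least $e^{-\theta s/\theta_1-C}>e^{-s}$, contradicting (3.1). This proves (7.4).

Next, let $f$ be a ground state of a finite set $D$, and let $f_x=f\mathbf 1_{B(x,n)}$. Then $\sum_x\|f_x\|_2^2=(2n+1)^d\|f\|_2^2$, while
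$$\sum_x\langle f_x,(\lambda_1(D)-H_D)f_x\rangle=(2n+1)^{d-1}\sum_y\sum_{y'\sim y}f(y)f(y')\le2d(2n+1)^{d-1}\|f\|_2^2.$$
So some box $B(x,n)$ meeting $D$ has $\lambda_1(B(x,n))\ge\lambda_1(D)-\gamma$. Combining this with (7.4) and Lemma 2.2 gives
$$\mathbb P\big(\lambda_2(B(z,L'))>a_r-\gamma\big)\le N^Ce^{-2s/\theta_2}.$$
By $(*)$, w.h.p. every island has spectral gap at least $\gamma$. Since $\varphi=f/\|f\|_1$ and $\|f\|_1\ge\|f\|_2$, Lemma 7.1 completes the proof. ∎

**Proof of (v).** Put $E=\alpha(N)^{-2}$. By (4.3) and the hypothesis, almost surely all islands satisfy $|Z|\le CT$ and $\lambda\ge-(1+o(1))E$. Choose $\gamma>0$ with
$$1+3\gamma<\lim_{N\to\infty}\frac{\alpha(N)^2}{\alpha(3N/4)^2}.$$
We claim that for large $T$,
$$\mathbb P\big(\lambda_1(B(0,L'))>-(1+2\gamma)E\big)\le T^{-2d/3}.$$
Otherwise, along a subsequence and with probability tending to one, $B(0,T^{0.7})$ contains a box of radius $L'$ with such an eigenvalue. Lemma 4.1 then gives $T^{-3/4}\log U(T^{3/4})\ge-(1+3\gamma)E$. This contradicts the hypothesis.

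By Lemma 2.2 and a union bound over $|z|\le CT$, w.h.p. all the boxes $B(z,L')$ have $\lambda_2\le-(1+2\gamma)E$. So almost surely, for large $T$, every island has spectral gap at least $\gamma E$. Lemma 7.1 applies with $k\le C\alpha(N)$.

Finally, $\xi\le0$ and $\lambda\ge-2E$ imply that the normalised ground state satisfies
$$f=e^{-\lambda/E}e^{H_B/E}f\le e^2e^{\Delta/E}f\le CE^{d/2}\|f\|_1,$$
by the usual heat kernel bound on $\mathbb Z^d$. Hence $\max\varphi\le C\alpha(N)^{-d}$, which proves the bound on $M_1(t,0)$.

The same inequality gives $1=\|f\|_2^2\le CE^{d/2}\|f\|_1^2$, so $\|f\|_1\ge ck^{d/2}$. By Lemma 7.1, $\varphi$ has mass at most $C2^{-j/4}$ outside $B(x_0,jk)$. This is localisation on scale $\alpha(\log t)$. ∎
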